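# Tensors on log canonical pairs have logarithmic poles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every reflexive covariant tensor on a log canonical pair, and every adapted tensor on a cover of it, has at most logarithmic poles on a resolution. This proves the extension statement in Langer's conjectural characterisation of log canonical pairs by symmetric differentials. On an arbitrary normal algebraic pair, all tensors extend in this sense as soon as the pluricanonical forms do. We also obtain regular extension and functorial pull-back for adapted forms of every degree over klt pairs. For log canonical pairs we deduce Bogomolov–Sommese vanishing on all covers and the Kebekus–Rousseau irregularity conjecture.

## 1. Introduction

A *variety* is a normal irreducible complex analytic space; algebraic varieties are included. A *pair* $(X,\Delta)$ is a variety with a $\mathbb Q$-divisor whose coefficients lie in $[0,1]$. For a log resolution $\pi:\tilde X\to X$, let $\tilde\Delta$ be the strict transform of $\Delta$ plus the reduced exceptional divisor.

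A *tensor of degree $m$* is a meromorphic section of $(\Omega^1_X)^{\otimes m}$. Differential forms, symmetric differentials and pluricanonical forms are examples. At a general point of a prime divisor $D=\{x_1=0\}$ with coefficient $b\ge0$ in $\Delta$, consider the multivalued frame
$$x_1^{-b}dx_1,\ dx_2,\ \dots,\ dx_n.\tag{1}$$
A tensor is *$\Delta$-regular*, or just *regular*, if its coefficients in this frame are bounded for every $D$. Let $\mathcal T^m(X,\Delta)$ be the sheaf of regular tensors. For $\Delta=0$ it is the reflexive hull of $(\Omega^1_X)^{\otimes m}$.

A *quasi-cover* $\gamma:Y\to X$ is a quasi-finite morphism of varieties of equal dimension. A tensor on $Y$ is *adapted* if its coefficients in the pull-back of (1) are bounded at the general point of every prime divisor of $Y$. A *$\mathcal C$-pair* is a pair with coefficients $1-1/k$, where $k\in\mathbb N\cup\{\infty\}$. For these, the adapted $p$-forms are the sections of the sheaf $\Omega^{[p]}_{(X,\Delta,\gamma)}$ of [KR, Núñ].

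### Previous results

Reflexive $p$-forms on $X$ itself extend with logarithmic poles if the pair is log canonical (lc), and without poles if it is klt. This is due to Greb–Kebekus–Kovács–Peternell [GKKP]. Kebekus–Schnell [KS] showed that extension of top forms implies extension of all forms. These theorems do not control tensors, because a reflexive tensor need not be a sum of products of reflexive forms.

Langer [Lan03, 4.1–4.7] calls a pair *1-log canonical* if all its adapted symmetric differentials extend with logarithmic poles. He proposed a conjectural characterisation of lc pairs in these terms, and noted its analogue for $q$-forms. For surfaces, see [Miy, Lan01, Lan03]. In higher dimension, Graf [Gra] extended sections of powers of a rank-one sheaf of forms to a dlt model.

On covers, extension of adapted forms was known in three cases:

* forms of all degrees over locally uniformizable $\mathcal C$-pairs (Kebekus–Rousseau [KR]);
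* 1-forms over klt $\mathcal C$-pairs (Núñez [Núñ]);
* 1-forms over quasi-projective dlt $\mathcal C$-pairs (Kebekus–Rousseau–Touzet [KRT, Theorem 1.6]).

### New results

**Theorem 1.** *Let $(X,\Delta)$ be lc.*

1. *For every log resolution and every $m$, we have $\pi_*\mathcal T^m(\tilde X,\tilde\Delta)=\mathcal T^m(X,\Delta)$.*
2. *An adapted tensor on a quasi-cover $Y\to X$ has at most a logarithmic pole along every prime divisor on every modification of $Y$.*

In particular, lc pairs are 1-log canonical in every dimension, and likewise for $q$-forms. Section 8 decides the converse for $q=1$: it holds for surfaces and fails in every higher dimension. Logarithmic poles are unavoidable, as $dx^2$ on $\mathbb C^2/\pm1$ shows.

The next theorem is the analogue for tensors of the Kebekus–Schnell theorem. It makes no assumption on the singularities, and $K_X+\Delta$ need not be $\mathbb Q$-Cartier.

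**Theorem 2.** *For an algebraic pair $(X,\Delta)$, the following are equivalent.*

1. *$\pi_*\mathcal O(k(K_{\tilde X}+\tilde\Delta))=\mathcal O(k(K_X+\Delta))$ for all sufficiently divisible $k>0$.*
2. *$\pi_*\mathcal T^m(\tilde X,\tilde\Delta)=\mathcal T^m(X,\Delta)$ for all $m$.*

For alternating tensors, the poles disappear over the klt locus.

**Theorem 3.** *Let $(X,\Delta)$ be lc, let $\gamma:Y\to X$ be a quasi-cover, and let $\Sigma\subset Y$ be the preimage of the non-klt locus. Let $\sigma$ be an adapted $p$-form on $Y$, for any $p$.*

1. *On every resolution $\rho:\tilde Y\to Y$, the form $\rho^*\sigma$ is holomorphic outside $\rho^{-1}\Sigma$.*
2. *Let $f:W\to Y$ be a morphism from a manifold such that $f^{-1}\Sigma$ lies in an snc divisor $B$. There is a unique form $f^\natural\sigma\in H^0(W,\Omega^p_W(\log B))$ that equals $g^*\rho^*\sigma$ for every local lift $g$ of $f$ to $\tilde Y$. This pull-back is compatible with composition.*

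The image of $f$ may lie in the singular locus of $Y$. For dlt pairs, $\Sigma=\gamma^{-1}\lfloor\Delta\rfloor$, so Theorem 3 answers [KR, Question 15.1] for all dlt pairs.

**Corollary 4.** *Let $(X,\Delta)$ be an lc $\mathcal C$-pair with $X$ compact Kähler.*

1. *For every finite cover $\gamma$, each rank-one subsheaf of $\Omega^{[p]}_{(X,\Delta,\gamma)}$ has $\mathcal C$-Kodaira–Iitaka dimension at most $p$.*
2. *If $(X,\Delta)$ is special, its augmented irregularity satisfies $q^+(X,\Delta)\le\dim X$.*

Part 1 answers [KR, Question 15.6] for lc pairs. The projective case with $\gamma=\mathrm{id}$ is Graf's theorem [Gra]. Part 2 proves [KR, Conjecture 6.17] for lc pairs. It was known for locally uniformizable pairs and for projective dlt pairs [KRT, Theorem 1.3], and we reduce to the first of these cases.

### Method

Núñez observes that a klt $\mathcal C$-pair has smooth uniformizing covers in codimension two, and that extension can be tested on finite covers. He crosses the remaining locus with a Flenner-type theorem, which confines the argument to 1-forms.

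We apply a similar codimension-two reduction, using index-one covers, along the exceptional divisors of a minimal model program. There, codimension two is all that matters. A pole produces a tensor vanishing on an ample divisor of a log Fano or log Calabi–Yau fibre, and a theorem of Campana–Păun forbids this. The use of residues on minimal models follows [GKKP] and [Gra].

### Standard tools

We use the negativity lemma, adjunction and the basic properties of dlt pairs [KM]. We also use the following facts for a klt pair that is projective and bimeromorphic over a base. It has a relative log canonical model. If it is $\mathbb Q$-factorial, the relative minimal model program (MMP) with ample scaling terminates.

These facts are proved in [BCHM]. In the analytic category they hold after shrinking the base around any given point [Fuj, Theorems 1.2 and 1.7]. We shrink without further mention.

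## 2. Orders of tensors

At a general point of $D=\{x_1=0\}$, write $\sigma=\sum_I\sigma_I\,dx_I$ with $I\in\{1,\dots,n\}^m$. Let $|I|_1$ be the number of entries of $I$ equal to $1$. For $b\in[0,1]$ put
$$\nu^b_D(\sigma)=\min_I\big(\operatorname{ord}_D\sigma_I+b|I|_1\big).$$
This is the order of $\sigma$ in the frame (1). It is independent of the coordinates, since two such frames differ by a bounded matrix with bounded inverse.

Write $\nu_D^{\log}=\nu_D^1$. "At most a logarithmic pole" means $\nu^{\log}_D\ge0$. For $\sigma\ne0$ define
$$\operatorname{div}_\Delta\sigma=\sum_D\nu_D^{\operatorname{mult}_D\Delta}(\sigma)\,D .$$
Thus $\sigma$ is regular if and only if $\operatorname{div}_\Delta\sigma\ge0$. We use two elementary facts.

**(F1)** The order $\nu^b_D$ is nondecreasing in $b$ and additive on tensor products. By Gauss's lemma it is also a valuation on the symmetric algebra of $(\Omega^1)^{\otimes m}$, whose graded pieces we regard as spaces of tensors by symmetrisation.

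**(F2)** On an snc pair, a regular tensor is a section of $\Omega^1_X(\log\lceil\Delta\rceil)^{\otimes m}$. Hence its pull-back by a generically submersive meromorphic map has $\nu^{\log}\ge0$ along every prime divisor.

Allowing tensors of all degrees lets us eliminate covers.

**Lemma 2.1.** *Let $\gamma:Y\to X$ be a finite cover of degree $d$, and let $\sigma$ be adapted of degree $m$. There are regular tensors $c_k\in\operatorname{Sym}^k((\Omega^1_X)^{\otimes m})$ with*
$$\sigma^d+\gamma^*c_1\,\sigma^{d-1}+\dots+\gamma^*c_d=0.\tag{2}$$

*Proof.* Over a general point of $X$, the tensor $\sigma$ has $d$ branches. Up to sign, let the $c_k$ be their elementary symmetric functions. These are meromorphic on $X$. Their coefficients in (1) are bounded because those of the branches are. ∎

We also need a device from linear algebra. Let $0\to U\to V\to V/U\to0$ be exact and let $0\neq s\in V^{\otimes m}$. Choose a maximal set $J$ of slots such that projecting these slots to $V/U$ gives a nonzero result. By maximality, the result lies in $(V/U)^{\otimes J}\otimes U^{\otimes J^c}$. We call it a *leading part* of $s$. The set $J$ is empty exactly when $s\in U^{\otimes m}$.

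## 3. Tensors on projective pairs

Let $(V,D)$ be a projective snc pair, and let $\kappa:V'\to V$ be an adapted Galois Kawamata cover. Let $\mathcal V$ be the orbifold cotangent bundle on $V'$, locally generated by the pull-backs of the forms $x_i^{-b_i}dx_i$. Its determinant is $\kappa^*(K_V+D)$. Fix a movable curve class $\alpha$ on $V$ and compute slopes with $\kappa^*\alpha$. We use three results from [CP, Theorems 1.3 and 1.4, and §2.3].

* **(CP1)** If $K_V+D$ is pseudoeffective, every quotient of $\mathcal V$ has nonnegative degree.
* **(CP2)** Let $\mathcal F\subset\mathcal V^\vee$ be saturated and Galois invariant, with $\mu_{\min}(\mathcal F)>\max\{0,\frac12\mu_{\max}(\mathcal V^\vee/\mathcal F)\}$. Then $\mathcal F$ is generically the pull-back of the relative tangent sheaf of a dominant rational map from $V$.
* **(CP3)** $\mu_{\max}(\mathcal V^{\otimes m})=m\,\mu_{\max}(\mathcal V)$.

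**Lemma 3.1.** *Let $(G,\Gamma)$ be a projective lc pair of dimension $d\geq1$. Let $H$ be ample, and let $\tau\ne0$ be a tensor of degree $m$.*

(a) *If $K_G+\Gamma$ is nef and $\operatorname{div}_\Gamma\tau\ge M$ with $M$ $\mathbb Q$-Cartier, then $m(K_G+\Gamma)-M$ is pseudoeffective.*

(b) *If $-(K_G+\Gamma)$ is nef, then $\operatorname{div}_\Gamma\tau\cdot H^{d-1}\le0$.*

(c) *If $(G,\Gamma)$ is klt, $-(K_G+\Gamma)$ is ample and $\tau$ is regular, then $m=0$.*

*Proof.* Let $\mu:V\to G$ be a log resolution and put $D=\tilde\Gamma$. The saturated line subsheaf of $\mathcal V^{\otimes m}$ spanned by $\tau$ is $\mathcal O(\kappa^*\operatorname{div}_D\tau)$.

(a) The divisor $K_V+D$ is pseudoeffective, so (CP1) gives $\mu_{\max}(\mathcal V)\le\deg\mathcal V$ for every $\alpha$. By (CP3) and the duality of the movable and pseudoeffective cones [BDPP],
$$m(K_V+D)-\operatorname{div}_D\tau\quad\text{is pseudoeffective.}\tag{3}$$
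Pushing forward to $G$ gives (a).

(b) Choose a general $\Theta\sim_{\mathbb Q}-(K_G+\Gamma)+\varepsilon H$ such that $(G,\Gamma+\Theta)$ is lc. Apply (3) to this pair and intersect with $(\mu^*H)^{d-1}$. By (F1), $\operatorname{div}_\Gamma\tau\cdot H^{d-1}\le m\varepsilon H^d$. Let $\varepsilon\to0$.

(c) (Compare [Cam].) Take $\alpha=(\mu^*H)^{d-1}$, so that $\deg\mathcal V<0$. If $m>0$, then $\mu_{\max}(\mathcal V)\ge0$ by (CP3). Let $\mathcal N$ be the largest term of the Harder–Narasimhan filtration with all slopes nonnegative. Then $0\ne\mathcal N\ne\mathcal V$, and the annihilator of $\mathcal N$ satisfies the hypotheses of (CP2). Hence $\mathcal N$ is generically the pull-back of $\Omega^1_T$ for a dominant map $G\dashrightarrow T$ with $\dim T>0$.

Let $\omega$ be the pull-back of a nonzero rational top form on $T$. It spans $\det\mathcal N$ generically, so $\operatorname{div}_\Gamma\omega\cdot H^{d-1}\ge0$.

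Let $F$ be a component of the preimage of a general hypersurface $\{t_1=0\}$ of $T$. At a general point of $F$, the form $\omega$ is a multiple of $dt_1\wedge\dots\wedge dt_{\dim T}$. Therefore $\nu_F^b(\omega)=\nu^0_F(\omega)+b$.

Choose an effective Cartier divisor $F'\ge F$. For small $\varepsilon>0$, the pair $(G,\Gamma+\varepsilon F')$ is still klt and log Fano. But $\operatorname{div}_{\Gamma+\varepsilon F'}\omega\cdot H^{d-1}>0$, contradicting (b). ∎

## 4. Adjunction for tensors

Let $K_X+\Delta$ be $\mathbb Q$-Cartier, and let $S$ be a normal $\mathbb Q$-Cartier component of $\lfloor\Delta\rfloor$. Write $(K_X+\Delta)|_S=K_S+\Delta_S$, and assume that the different $\Delta_S$ has coefficients at most one. At general points of $S$ we have the residue sequence
$$0\to\Omega^1_S\to\mathcal E:=\Omega_X^1(\log S)|_S\to\mathcal O_S\to0.$$
A local equation $h$ of a Cartier multiple $\ell S$ splits this sequence by means of $\theta=dh/(\ell h)$.

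A regular tensor $\sigma$ restricts to a section $\bar\sigma$ of $\mathcal E^{\otimes m}$. Expand it as
$$\bar\sigma=\sum_J\theta^{\otimes J}\otimes\tau_J,$$
where $\theta$ occupies the slots in $J$. The $\tau_J$ are tensors on $S$; their meromorphy can be seen on a log resolution. Consider the following property.

**(R)** *For every locally defined $\Delta$-regular $\sigma$, all the $\tau_J$ are $\Delta_S$-regular.*

Changing $h$ changes $\theta$ by a holomorphic form, so (R) does not depend on $h$.

**Lemma 4.1.** *Assume (R). Let $S\to T$ be a projective surjection with connected fibres. Let $G$ be a general fibre and put $\Delta_G=\Delta_S|_G$. Suppose that $\sigma$ has degree $m$, that $M$ is $\mathbb Q$-Cartier, and that $\operatorname{div}_\Delta\sigma\ge M$ with equality along $S$.*

*Then there are $k>0$, a Cartier divisor $M_G\sim kM|_G$, and a tensor $\tau\ne0$ on $G$ of degree at most $km$, such that $\operatorname{div}_{\Delta_G}\tau\ge M_G$.*

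*Proof.* Choose $k$ such that $\mathcal L=\mathcal O(kM)$ is a line bundle. Then $\sigma^{\otimes k}$ is a regular $\mathcal L^{-1}$-valued tensor with nonzero restriction to $S$. Take a leading part for the residue sequence. Locally it is one of the $\tau_J$. So it is a nonzero $\Delta_S$-regular tensor with values in $\mathcal L^{-1}|_S$.

Next take a leading part for $\Omega^1_S\to\Omega^1_{S/T}$. Expand the slots coming from $T$ in local coordinates $t$ on $T$, and restrict a nonzero coefficient to $G$.

At a general point of any prime divisor of $G$, there are coordinates $(x_1,\dots,x_d,t)$ on $S$ in which $\operatorname{Supp}\Delta_S$ is empty or equals $\{x_1=0\}$. In these coordinates the coefficients of the new tensor are restrictions of coefficients of the old one, with the same number of factors $dx_1$. So the new tensor is $\Delta_G$-regular. Multiplying it by a rational section of $\mathcal L|_G$ gives $\tau$. ∎

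**Lemma 4.2.** *If $(X,\Delta)$ is dlt, then (R) holds.*

*Proof.* We check regularity at a general point of a prime divisor $P\subset S$. If $P$ is an lc centre, the pair is snc there and the assertion is immediate in coordinates. Otherwise the pair is plt there. Write $\Delta=S+B$.

*Step 1: pass to a smooth cover.* Take the local index-one cover $X'\to X$ of $S$, which is étale in codimension one. The pulled-back pair $(X',S'+B')$ is plt, so the Cartier divisor $S'$ is normal. Hence $X'$ is smooth at a general point of the preimage $P'$ of $P$.

Let $S'\to S$ be given by $u=x^r$ transversally to $P'$. Let $\delta$ be the coefficient of $P$ in $\Delta_S$, and let $b$ be the coefficient of $P'$ in $B'|_{S'}$. Adjunction gives $1-b=r(1-\delta)$, so
$$u^{-\delta}du=r\,x^{-b}dx.$$
Regularity along $P$ is therefore equivalent to regularity along $P'$.

We may thus assume that $X$ has coordinates $(x,y,z)$, where $z=(z_3,\dots,z_n)$, with
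$$S=\{y=0\},\qquad P=\{x=y=0\},\qquad B|_S=bP,\quad b\le 1.$$
Near a general point of $P$, the projection of $\operatorname{Supp}B$ to the $(y,z)$-space is finite, and étale off $\{y=0\}$. Extracting a root of $y$ preserves regular tensors, $S$ and $B|_S$, and only rescales $\theta=dy/y$. After doing so we have
$$B=\sum_ib_i\{x=a_i(y,z)\},\qquad a_i(0,z)=0,\qquad\sum_i b_i=b\le1,\tag{4}$$
with distinct holomorphic functions $a_i$.

We prove (R) in the situation (4) by induction on $\max_{i\ne j}\operatorname{ord}_y(a_i-a_j)$. If there is at most one branch, we take this number to be $0$; the pair is then snc and (R) holds.

*Step 2: a logarithmic bound.* Blow up $P$. Let $E$ be the exceptional divisor, and put $\Delta_1=S_1+B_1+E$, where $S_1$ and $B_1$ are the strict transforms. In the chart $x=x_1y$, the branches of $B_1$ are $x_1=a_i/y$. They miss $S_1$, and their contact orders have dropped by one. By induction, (R) holds for the component $E$ of $\Delta_1$.

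Let $\xi\ne0$ be any $\Delta$-regular tensor and put $c=\nu^{\log}_E(\xi)$. Apply Lemma 4.1 to $E\to P$ with $M=cE$. We obtain a tensor $\tau$ of some degree $m'$ on $G=\mathbb P^1$ with
$$-kc\le\deg\operatorname{div}_{\Delta_G}\tau=m'(-2+1+b)\le0.$$
So $c\ge0$, and $\xi$ is $\Delta_1$-regular. Looking at a general point of $S_1\cap E$ gives:

(∗) *In the frame $dx/x,\ dy/y,\ dz_j$, the coefficients of any $\Delta$-regular tensor restrict to functions on $S$ with no pole along $P$.*

*Step 3: the exact bound.* Let $\sigma$ be regular. Let $\sigma_I$ be one of its coefficients in the frame $dx,\ dy/y,\ dz_j$, and suppose that $dx$ occupies exactly $e$ slots of $I$. Contract these slots with $\partial_x$ to obtain a tensor $\xi$.

The field $\partial_x$ is holomorphic and tangent to $S$, so $\operatorname{div}_\Delta\xi\ge-eB$. Choose $N$ and $g$ with $NB=\operatorname{div}g$. Then $g^e\xi^{\otimes N}$ is regular. It has the coefficient $g^e\sigma_I^N$ at an index involving only $dy/y$ and the $dz_j$. By (∗),
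$$\operatorname{ord}_P(\sigma_I|_S)\ge-eb.$$
This is (R). ∎

## 5. Proof of Theorem 1

Let $\phi$ be a projective bimeromorphic morphism. Locally on the base, there is an effective Cartier divisor $A$ containing all exceptional divisors such that $-A$ is $\phi$-ample. To find one, take a nonzero section of the inverse of a $\phi$-ample line bundle, and multiply it by a function vanishing on the image of the exceptional locus.

**Proposition 5.1.** *Let $(X,\Delta)$ be dlt, and let $\phi:X\to X'$ be projective and bimeromorphic with $-(K_X+\Delta)$ $\phi$-nef. Suppose that every exceptional prime divisor is $\mathbb Q$-Cartier and has coefficient one in $\Delta$. Then every $\phi_*\Delta$-regular tensor on $X'$ is $\Delta$-regular on $X$.*

*Proof.* Work locally on $X'$ and choose $A$ as above. Suppose that $\sigma$ is regular on $X'$ but not on $X$. Let $\lambda>0$ be minimal with $\operatorname{div}_\Delta\sigma\ge-\lambda A$. Equality holds along some exceptional divisor $S$.

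Let $G$ be a general fibre of the Stein factorisation of $S\to\phi(S)$. Then $\dim G\ge1$, the pair $(G,\Delta_G)$ is projective and lc, and $-(K_G+\Delta_G)$ is nef. Lemmas 4.1 and 4.2 give a tensor $\tau\ne0$ on $G$ with $\operatorname{div}_{\Delta_G}\tau\geq M_G$, where $M_G\sim-k\lambda A|_G$ is ample. This contradicts Lemma 3.1(b). ∎

### Running the MMP

Let $(X,\Delta)$ be any pair and $\pi$ a projective log resolution. Put $\Lambda=K_{\tilde X}+\tilde\Delta$ and choose $A$ for $\pi$ as above. Run the $\Lambda$-MMP over $X$ with scaling of $-A$.

For rational $t>0$, the divisor $\Lambda-tA$ is relatively $\mathbb Q$-linearly equivalent to the log canonical divisor of a klt pair. The steps with scaling number greater than $t$ form an MMP with scaling for that pair, so there are finitely many of them. They lead to a $\mathbb Q$-factorial dlt pair $(X_t,\Delta_t)$ on which $\Lambda_t-tA_t$ is nef over $X$. A subscript $t$ denotes the transform on $X_t$.

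Regularity is a condition on prime divisors, so flips do not affect it. Every contracted divisor is exceptional over $X$ and so has coefficient one. Proposition 5.1 therefore applies to each divisorial contraction, and we obtain:

(∗∗) *Over any open subset of $X$, a tensor that is regular on $(X_t,\Delta_t)$ is regular on $(\tilde X,\tilde\Delta)$.*

### Proof of part 1

The statement is local on $X$, and by (F2) it is independent of the resolution. Since the pair is lc,
$$\Lambda=\pi^*(K_X+\Delta)+R$$
with $R\ge0$ exceptional. Choose $t>0$ so small that every component of $R$ has larger coefficient in $R$ than in $tA$.

The divisor $R_t-tA_t$ is nef over $X$, and its push-forward to $X$ is anti-effective. The negativity lemma gives $R_t\le tA_t$, which forces $R_t=0$. Hence $K_{X_t}+\Delta_t$ is numerically trivial over $X$. Apply Proposition 5.1 to $X_t\to X$, and then apply (∗∗).

### Proof of part 2

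Locally in the Euclidean topology, $\gamma$ is finite. Let $F$ be a prime divisor on a modification of $Y$. By part 1 and (F2), the coefficients in (2) satisfy $\nu_F^{\log}(\gamma^*c_k)\ge0$. If $\nu_F^{\log}(\sigma)$ were negative, then $\sigma^d$ would be the unique term of least order in (2), by (F1). This is impossible. ∎

## 6. Proof of Theorem 2

A $k$-canonical form $\omega$ is a tensor with $\operatorname{div}_\Delta\omega=\operatorname{div}\omega+k\Delta$. Hence condition 2 implies condition 1.

Assume condition 1. Both conditions are local and independent of the resolution. So let $\sigma$ be a regular tensor of degree $m\ge1$ on an affine open set $U$, and suppose that it is not regular on the resolution of $U$. We will produce a pluricanonical form that violates condition 1.

**Set-up.** Replace $X$ by a normal projective compactification of $U$ such that $X\setminus U$ is the support of an effective very ample divisor $H$. Extend $\Delta$ by closure. Condition 1 is now assumed only over $U$. We also write $H$ for its pull-backs, and put $n=\dim X$.

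Since $H$ is big on $\tilde X$, we can choose $A$ in Section 5 globally, with $Q=aH-A$ ample for some $a>0$. For all small $t$, the models $X_t$ are isomorphic in codimension one. By (∗∗), $\sigma$ is not regular on $X_t$ over $U$.

Let $\lambda>0$ be minimal with $\operatorname{div}_{\Delta_t}\sigma\ge-\lambda A_t$ over $U$. Equality holds along an exceptional divisor $S\not\subset\operatorname{Supp}H$. Let $\tilde S$ be its transform on $\tilde X$. For $e\gg0$ we have, on all of $X_t$,
$$\operatorname{div}_{\Delta_t}\sigma\ge M:=\lambda Q_t-eH,$$
with equality along $S$. The data $\lambda,\tilde S,e$ can be chosen independently of $t$. Take $e$ so large that
$$L=\Lambda+(2n+e/m)H$$
is big.

**A uniform bound on $S$.** The divisor $\Lambda_t+tQ_t$ is a klt log canonical class that is nef over $X$. By the cone theorem and the bound $2n$ on lengths of extremal rays,
$$N'_t=\Lambda_t+tQ_t+2nH$$
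is nef.

Choose a general $\Theta\sim_{\mathbb Q}tQ+2nH$ on $\tilde X$ with small coefficients. The steps leading to $X_t$ are $(\Lambda+\Theta)$-negative, so $(X_t,\Delta_t+\Theta_t)$ is dlt. Thus $(S,\Delta_S+\Theta_t|_S)$ is lc, with nef log canonical class $N_t'|_S$.

Apply Lemma 4.1 with $T$ a point, and then Lemma 3.1(a) to this pair. We find that $(mN_t'-M)|_S$ is pseudoeffective. Put
$$N_t=L_t+tQ_t=N'_t+(e/m)H.$$
Then $N_t$ is nef, and $(N_t-\frac\lambda mQ_t)|_S$ is pseudoeffective. Hence
$$N_t^{n-1}\cdot S\ \ge\ (\lambda/m)^{n-1}\operatorname{vol}(Q_t|_S)\ \ge\ (\lambda/m)^{n-1}Q^{n-1}\cdot\tilde S=:c>0.\tag{5}$$
The second inequality holds because sections of $kQ$ give sections of $kQ_t$, and such a section vanishes on $S$ only if it vanishes on $\tilde S$. The constant $c$ does not depend on $t$.

**Differentiating the volume.** The volume is a $C^1$ function on the big cone. At a nef and big class $N$, its derivative in the direction $S$ is $nN^{n-1}\cdot S$ [BFJ, Theorem A].

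Pushing sections forward gives
$$\operatorname{vol}(L+tQ+s\tilde S)\le\operatorname{vol}(N_t+sS)$$
for all $s$ near $0$. Equality holds at $s=0$, because the MMP steps are $(L+tQ)$-negative. The two derivatives at $s=0$ therefore agree, and by (5) they are at least $nc$. Letting $t\to0$ gives
$$\frac{d}{ds}\Big|_{s=0}\operatorname{vol}(L+s\tilde S)\ge nc>0.$$

So for some rational $s>0$ and divisible $k$, there is a section of $k(L+s\tilde S)$ that is not a section of $kL$. Over $U$, it is a section of $k(K_U+\Delta)$ with a worse than logarithmic pole along $\tilde S$. Since $\tilde S$ meets $\pi^{-1}U$, this contradicts condition 1. ∎

## 7. Proof of Theorem 3

The main point is that, over a klt pair, the leading term of a tensor along a divisor comes from the centre of that divisor. We use a plt blow-up and its residue sequence, as Xu–Zhuang [XZ] do for forms at a closed point.

**Proposition 7.1.** *Let $(X,\Delta)$ be klt, and let $\sigma$ be regular of degree $m$. Let $f:W\to X$ be a proper generically finite surjection from a manifold. Let $F\subset W$ be a prime divisor and put $Z=f(F)$. At general points of $F$, the restriction of $f^*\sigma$ to $\Omega^1_W(\log F)^{\otimes m}|_F$ lies in $(f^*\Omega^1_Z)^{\otimes m}$.*

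*Proof.* The restriction exists by Theorem 1 and (F2). By the identity theorem we may work near a general point of $Z$. If $Z$ is a divisor, the claim follows from $x^{-b}dx=x^{1-b}\,dx/x$ with $b<1$. Assume from now on that $\operatorname{codim}Z\ge2$.

*Step 1: a plt blow-up.* We recall the standard construction; compare [Xu, Lemma 1]. Take a log resolution $\pi$ of the pair and of the ideal of $Z$, carrying an effective exceptional divisor $A$ with $-A$ relatively ample. Write $I_Z\mathcal O_{\tilde X}=\mathcal O(-N)$. Near a general point of $Z$, every component of $N$ maps onto $Z$.

Let $a_i>0$ be the log discrepancies of the exceptional divisors $E_i$, and write $N+\varepsilon A=\sum n_iE_i$. Take $\varepsilon$ small and perturb the coefficients of $A$. Then $c=\min a_i/n_i$ is attained at a single divisor $E_0$, which is a component of $N$.

Choose a general effective $\Theta\sim_{\mathbb Q}-c\sum n_iE_i$ with small coefficients. Then
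$$K_{\tilde X}+\pi_*^{-1}\Delta+\Theta+\sum E_i=\pi^*(K_X+\Delta+\pi_*\Theta)+\sum r_iE_i,$$
where $r_0=0$ and $r_i>0$ for $i\ne0$. So $E_0$ is the only lc place of $(X,\Delta+\pi_*\Theta)$.

For small $\eta>0$, let $\phi:X'\to X$ be the log canonical model of the klt pair $(\tilde X,\pi_*^{-1}\Delta+\Theta+(1-\eta)\sum E_i)$. The transform of $\sum(r_i-\eta)E_i$ is $\phi$-ample. By negativity, every $E_i$ with $i\ne0$ is contracted. The divisor $E_0$ survives, since otherwise the defining property of the model would give $\sum(r_i-\eta)E_i\ge0$.

Let $S$ be the transform of $E_0$ and put $\Delta'=S+\phi_*^{-1}\Delta$. Then $-S$ is $\phi$-ample, $S=\phi^{-1}(Z)$, and $(X',\Delta')$ is plt. Moreover
$$K_{X'}+\Delta'=\phi^*(K_X+\Delta)+a_0S.$$
So a general fibre $(G,\Delta_G)$ of $S\to Z$ is klt and log Fano.

*Step 2: the claim along $S$.* By Theorem 1, $\sigma$ is $\Delta'$-regular. Suppose that $\bar\sigma\notin(\phi^*\Omega^1_Z)^{\otimes m}$. Put $\mathcal Q=\mathcal E/\phi^*\Omega_Z^1$. Generically on $G$ there is an exact sequence
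$$0\to\Omega^1_G\to\mathcal Q|_G\to\mathcal O_G\to0.$$
Take a leading part of $\bar\sigma$ for $\mathcal E\to\mathcal Q$, and take a nonzero coefficient with respect to coordinates on $Z$. This gives a nonzero meromorphic section $s$ of $\mathcal Q^{\otimes k}|_G$ with $k\ge1$. As in Lemma 4.1, property (R) shows that all components of $s$ with respect to a local splitting $\theta$ are $\Delta_G$-regular.

A leading part of $s$ for the residue map is a nonzero global regular tensor on $G$. By Lemma 3.1(c) it has degree zero. Hence the residue of $s$ in all $k$ slots is a nonzero constant, which we normalise to $1$.

Taking the residue in only $k-1$ slots gives a section of $\mathcal Q|_G$ with residue $1$. Locally it equals
$$\frac{dh_i}{\ell h_i}+\beta_i,$$
where $h_i$ is an equation of $\ell S$ and $\beta_i$ is a $\Delta_G$-regular 1-form. Since $\lfloor\Delta_G\rfloor=0$, the $\beta_i$ are holomorphic on $G_{\rm reg}$. They satisfy $\ell(\beta_j-\beta_i)=d\log(h_i/h_j)|_G$, so they define a holomorphic connection on $\mathcal O(\ell S)|_{G_{\rm reg}}$.

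It follows that $S$ has degree zero on a general complete intersection curve in $G$. This contradicts the ampleness of $-S|_G$.

*Step 3: the claim along $F$.* Let $z_j$ be functions on $X$ that restrict to coordinates on $Z$. By Step 2, $\bar\sigma=\sum u_I\,dz_I$. By (R), the $u_I$ have no poles on general fibres, so they are meromorphic functions on $Z$. Move to a point of $Z$ where they are holomorphic, and put $\sigma_0=\sum u_I(z)\,dz_I$ on $X$.

Then $\nu_S^{\log}(\sigma-\sigma_0)\ge1$, so $h_i^{-1}(\sigma-\sigma_0)^{\otimes\ell}$ is $\Delta'$-regular. The meromorphic map $W\dashrightarrow X'$ sends $F$ into $S$. Theorem 1 for $(X',\Delta')$ and (F2) give
$$\nu_F^{\log}(\sigma-\sigma_0)\ge\operatorname{ord}_F(h_i)/\ell>0.$$
So $\sigma$ and $\sigma_0$ have the same restriction to $F$. ∎

### Proof of part 1

Let $F\subset\tilde Y$ be a prime divisor not contained in $\rho^{-1}\Sigma$. Localise so that $\gamma$ is finite and $(X,\Delta)$ is klt. Let $Z$ be the image of $F$ in $X$.

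At a general point of $F$, let $V$ be the fibre of $\Omega^1_{\tilde Y}(\log F)^{\otimes p}$, and let $V_0\subset V$ be the subspace coming from $(\Omega_Z^1)^{\otimes p}$. By Theorem 1, $\sigma$ has a value $\bar\sigma\in V$. By Proposition 7.1, each $c_k$ in (2) has its value in $\operatorname{Sym}^kV_0$.

Thus (2) gives $\bar\sigma^d=0$ in the domain $\operatorname{Sym}(V/V_0)$, and so
$$\bar\sigma\in V_0.\tag{6}$$
In particular, the logarithmic $p$-form $\tilde\sigma=\rho^*\sigma$ has zero residue along $F$. It therefore has no pole along $F$.

### Proof of part 2

*Independence of the lift.* We first work outside $\Sigma$. Let $g_1,g_2:W\to\tilde Y$ be two lifts of $f$, with $W$ connected. We claim that $g_1^*\tilde\sigma=g_2^*\tilde\sigma$. It suffices to check this on a nonempty open subset of $W$.

Work locally on $Y$, and let $T$ be the smallest analytic subset containing $f(W)$. If $T=Y$, then $g_1=g_2$. Otherwise choose a higher resolution $\rho':Y'\to Y$ on which the preimage of $T$ is an snc divisor $\bigcup F_i$. Over a dense Zariski open set $T^\circ\subset T_{\rm reg}$, all its strata are submersive over $T^\circ$. After shrinking $W$, the map $f$ lands in $T^\circ$ and both $g_i$ lift to $Y'$.

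The map $T\to\gamma(T)$ is generically étale. So by (6), over $T^\circ$ the restriction of $\rho'^*\sigma$ to each $F_i$ is a section of the subbundle $\rho'^*\Omega^p_T\subset\Omega^p_{F_i}$. These sections agree on the intersections $F_i\cap F_j$. The fibres of $\rho'$ are compact and connected, so the sections come from a single form $\sigma_T$ on $T^\circ$. Both pull-backs equal $f^*\sigma_T$, which proves the claim.

*Construction.* We may take $\rho^{-1}\Sigma$ to be an snc divisor. Resolve a component of $W\times_Y\tilde Y$ that dominates $W$. This gives a proper surjection $h:W'\to W$ from a manifold, and a map $g:W'\to\tilde Y$ with $\rho g=fh$.

By part 1 and Theorem 1, the form $g^*\tilde\sigma$ has at most logarithmic poles, and only over $B$. Apply the claim to local sections of $h$. It shows that $g^*\tilde\sigma=h^*\alpha$ for a form $\alpha$ on a dense Zariski open subset of $W$.

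At a general point of any prime divisor $\{x_1=0\}$ of $W$, the map $h$ has a local multisection of the form $x_1=u^e$. A form is holomorphic, or logarithmic, if its pull-back under $x_1=u^e$ is so [GKK, Corollary 2.12]. Hence $\alpha$ extends to a section $f^\natural\sigma$ of $\Omega^p_W(\log B)$. The claim gives the stated characterisation.

*Composition.* Let $k:W_1\to W$ be a morphism such that $fk$ also satisfies the hypothesis. On a nonempty open set, $k$ has a lift $k'$ to $W'$. There,
$$k^*f^\natural\sigma=(gk')^*\tilde\sigma=(fk)^\natural\sigma.$$
The identity theorem finishes the proof. ∎

## 8. Applications

### Proof of Corollary 4

Let $\gamma:Y\to X$ be a finite cover, and let a meromorphic $p$-form $\omega$ span the given sheaf generically. The $\mathcal C$-Kodaira–Iitaka dimension of the sheaf is the Iitaka dimension of the linear series
$$R_k(\omega)=\{u\text{ meromorphic on }Y:\ u\,\omega^{\otimes k}\text{ is adapted}\}.$$

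For part 1, take a Kähler resolution $\tilde Y$ with an snc divisor $B$ containing the exceptional locus and the preimage of $\operatorname{Supp}\Delta$. Let $\mathcal L\subset\Omega^p_{\tilde Y}(\log B)$ be the saturated line bundle spanned by $\omega$. Theorem 1 gives $R_k(\omega)\subset H^0(\tilde Y,\mathcal L^k)$.

The classical Bogomolov–Sommese theorem says that $\kappa(\mathcal L)\le p$. See [EV, Corollary 6.9]; Bogomolov's argument by closedness of logarithmic forms also applies to compact Kähler manifolds. This proves part 1.

For part 2, recall that the pair is *special* if, for $\gamma=\mathrm{id}$, equality never holds in part 1 with $p>0$. Recall also that $q^+$ is the supremum, over all finite covers, of the dimension of the space of adapted 1-forms.

By Theorem 1(1), the pairs $(X,\Delta)$ and $(\tilde X,\tilde\Delta)$ have the same series $R_k(\omega)$. So the Kähler snc $\mathcal C$-pair $(\tilde X,\tilde\Delta)$ is special. It is locally uniformizable, so $q^+(\tilde X,\tilde\Delta)\le\dim X$ by [KRT, Theorem 1.3].

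By Theorem 1(2), an adapted 1-form on a cover $Y$ of $X$ stays adapted on the normalised main component of $Y\times_X\tilde X$. Hence $q^+(X,\Delta)\le q^+(\tilde X,\tilde\Delta)\le\dim X$. ∎

### The converse in Langer's characterisation

For completeness, we record when extension of symmetric differentials alone forces log canonicity. Here $K_X+\Delta$ is $\mathbb Q$-Cartier. By the argument of Lemma 2.1 in $\operatorname{Sym}\Omega^1$, it is enough to test extension on $X$ itself.

*The converse fails in dimension $n\ge3$.* Let $X$ be the affine cone over a smooth hypersurface $V\subset\mathbb P^n$ of degree at least $n+2$. It is not lc. Suppose that a symmetric differential has logarithmic order $-k<0$ along the exceptional divisor of the blow-up of the vertex. A leading part is then a nonzero section of $\operatorname{Sym}^j\Omega^1_V\otimes\mathcal O_V(-k)$ for some $j\ge0$. No such section exists, because $H^0(V,\operatorname{Sym}^j\Omega_V^1)=0$ for $j>0$ [Sak].

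*The converse holds for surfaces.* Let $(X,\Delta)$ be a surface germ that is not lc, so some log discrepancy $a_i$ is negative. By negative definiteness, there is an effective exceptional divisor $A$ such that $-A$ is relatively very ample and
$$(K_{\tilde X}+\tilde\Delta)\cdot A=\sum a_iE_i\cdot A>0.$$
Let $\mathcal S$ be the bundle of $\tilde\Delta$-regular symmetric differentials of degree $m$. It has rank $m+1$, and $c_1(\mathcal S)=\binom{m+1}2(K_{\tilde X}+\tilde\Delta)+O(m)$. Riemann–Roch gives $\chi(\mathcal S(A)|_A)>0$ for $m\gg0$.

A general section of $\mathcal O(-A)$ vanishes on a Stein curve, so it induces a surjection $H^1(\mathcal S(A))\to H^1(\mathcal S)$. Therefore
$$\dim H^0(\mathcal S(A))/H^0(\mathcal S)=\chi(\mathcal S(A)|_A)+h^1(\mathcal S(A))-h^1(\mathcal S)>0.$$
So some regular symmetric differential on $X$ has a worse than logarithmic pole.
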